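\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\eps}{\epsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[The sixth moment on the sphere]{Arithmetic and the sixth moment of eigenfunctions on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
B\"ocherer, Sarnak and Schulze-Pillot conjectured that the moments of Hecke
eigenfunctions on the two dimensional sphere tend to those of the Gaussian. Beyond
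the fourth, these moments are no longer mean values of $L$-functions. We show that
triple product $L$-functions nevertheless control them up to order six. All moments
of real order $p<6$ are bounded, and the sixth is $O(\nu^\eps)$ in the degree $\nu$.
The coefficients of the expansion of an eigenfunction about a random point have
Gaussian moments of order six, once they are averaged over $\nu^\eps$ consecutive
indices. These results hold unconditionally for a set of eigenfunctions of density
one, and for all eigenfunctions under the Lindel\"of hypothesis.
\end{abstract}
\maketitle

\section{Introduction}

According to Berry \cite{Be}, a Laplace eigenfunction of large eigenvalue on a
chaotic surface should look locally like a Gaussian random wave. On the round sphere
this can only be true for a well chosen basis of each eigenspace. B\"ocherer, Sarnak
and Schulze-Pillot \cite{BSS} proposed that the Hecke basis is such a choice.

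Let $D$ be a definite quaternion algebra over $\Q$ of class number one, so that its
discriminant $N$ is $2,3,5,7$ or $13$. Let $R$ be a maximal order and write $n(\gamma)$
for the reduced norm. The group $G=D_\infty^\times/\R^\times=SO(3)$ acts on the space
$H_\nu$ of spherical harmonics of degree $\nu$, whose dimension is $d=2\nu+1$. We
give $G$ and $S^2$ their invariant probability measures. The Hecke operators
$$T_n=\frac1{|R^\times|\sqrt n}\sum_{\gamma\in R,\ n(\gamma)=n}\gamma$$
are diagonalized on the $R^\times$-invariant part of $H_\nu$ by an orthonormal basis
$\cB_\nu$ of real functions. In this normalization, Conjecture 2 of \cite{BSS} reads:

\medskip\noindent
{\bf Conjecture.} {\it For each integer $q\ge0$ and $\psi\in\cB_\nu$, the integral
$\int_{S^2}\psi^q$ tends to the $q$-th moment of the standard Gaussian as
$\nu\to\infty$.}
\medskip

The case $q=3$ is proved in \cite{BSS}; see \cite{WZ} for cubic moments without
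arithmetic assumptions. For Maass forms on the modular surface the fourth moment was
evaluated under the Lindel\"of hypothesis by Buttcane and Khan \cite{BK}, bounded by
Ki \cite{Ki}, and evaluated unconditionally by Zhu \cite{Zh}.

Much less is known for larger $q$, and the closing remarks of \cite{BSS} explain why
the triple product formula does not extend to more factors. Sogge's bound
$\|\psi\|_6\ll\nu^{1/6}$ holds for all spherical harmonics \cite{So1}, and VanderKam
\cite{Va} proved $\|\psi\|_\infty\ll\nu^{5/12+\eps}$ for Hecke eigenfunctions. Under the
Lindel\"of hypothesis Sanchez Garza \cite{SG} obtained equidistribution of mass in caps
of radius $\nu^{-1/3+\eps}$ and, following Humphries \cite{Hu}, in almost all caps of
radius $\nu^{-1+\eps}$. The method of Hezari--Rivi\`ere and Sogge \cite{HR,So2} turns
equidistribution at the first of these radii into $\|\psi\|_6\ll\nu^{1/9+\eps}$. For
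$L^6$-norms on hyperbolic surfaces see \cite{HH,GL}.

Berry's prediction concerns the whole expansion of $\psi$ about a random point. Let
$e_m$ ($|m|\le\nu$) be the usual orthonormal basis of $H_\nu$ attached to the north
pole $x_0$, and write
$$\psi(gx)=d^{-1/2}\sum_m u_m(g)\,e_m(x)\qquad(g\in G,\ x\in S^2).$$
Then $u_0(g)=\psi(gx_0)$, and $u_m$ is the $m$-th normalized covariant derivative of
$\psi$. It is a Hecke eigenfunction of spin $m$ with the same eigenvalues as $\psi$.
The random wave model says that $u_0,u_1,u_2,\dots$ become independent standard
Gaussians, real for $m=0$ and complex otherwise. In particular it predicts
$\int|u_m|^6\to6$ for $m\ge1$. We prove the following.

\medskip\noindent
{\bf Theorem.} {\it There is a subset of density one of $\bigcup_\nu\cB_\nu$ on
which, for every $\eps>0$:
\begin{itemize}
\item[(i)] $\int_{S^2}|\psi|^p\ll_p1$ for every real $0<p<6$, and
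$\int_{S^2}\psi^6\ll\nu^\eps$;
\item[(ii)] for integers $1\le M\le\nu^{1/50}$,
$$\frac1M\sum_{m=1}^M\int_G|u_m|^6=6+O(\nu^\eps M^{-1/28}).$$
\end{itemize}
The Lindel\"of hypothesis for triple product $L$-functions implies {\rm(i)} and
{\rm(ii)} for all Hecke eigenfunctions.}
\medskip

Proposition \ref{wick} gives all mixed moments of order six in the same sense, and
those of order four without any average. Hence the real functions
$\sqrt2\operatorname{Re}u_m$ satisfy the Conjecture for all $q\le7$ on average over
$1\le m\le\nu^\delta$, however small $\delta>0$ is. (Their odd moments vanish by
symmetry.) There is no average over $\psi$ in (ii). We know of no earlier asymptotic
formula of order six for individual Hecke eigenforms.

This falls short of the Conjecture for $q=5$ and $q=6$. For $\psi$ itself we obtain
only the upper bounds (i), and without a hypothesis we do not reach every
eigenfunction.

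The arithmetic enters through one mean square estimate for quadratic expressions in
the $u_m$. A large value of $\psi$ forces excess mass on some cap, and that estimate
shows such caps to be just rare enough to compensate the loss in Sogge's inequality.
This gives (i). The passage through all scales is in the spirit of \cite{GMW}. The
fourth moment is Gaussian because four unit vectors in the plane with sum zero come
in opposite pairs, a fact also used in \cite{Zh}. For six vectors this fails. The
average over $m$ supplies one more equation, and the three equations together force a
pairing again. To control large values in this step we combine a null form estimate
in the style of \cite{PV} with the broad--narrow dichotomy of \cite{BG}.

\section{Moments}

We begin with the link to $L$-functions. Throughout, $\nu$ is large, $\eps>0$ is
arbitrarily small and may change from line to line, and implied constants may depend
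on $\eps$.

The basis $e_m$ satisfies $\overline{e_m}=(-1)^me_{-m}$ and
$$J_3e_m=me_m,\qquad J_+e_m=c_me_{m+1},\qquad J_-e_{m+1}=c_me_m,$$
where $c_m^2=\nu(\nu+1)-m(m+1)$ and $J_\pm=J_1\pm iJ_2$ are the usual angular momentum
operators. Put $k_\theta=\exp(i\theta J_3)$. For any $\phi\in H_\nu$ let
$u^\phi(g)=\sqrt d\,g^{-1}\phi$, with coordinates $u^\phi_m(g)$ in this basis. We omit
$\phi$ when it is understood. Then
$$u_m(gk_\theta)=e^{-im\theta}u_m(g),\qquad \int_Gu_m\overline{u_n}=\delta_{mn}\|\phi\|^2,$$
and $u_{-m}=(-1)^m\overline{u_m}$ if $\phi$ is real.

Under conjugation, $\operatorname{End}H_\nu\cong\bigoplus_{l=0}^{2\nu}H_l$. We write $A_l$
for the components of an operator $A$, and measure them in the Hilbert--Schmidt
norm. Let $\Pi=\Pi_\phi$ be the operator $v\mapsto\langle v,\phi\rangle\phi$ and put
\begin{equation}\label{tl}
t_l=t_l(\phi)=\sqrt d\,\|\Pi_l\|,\qquad\text{so that}\qquad\sum_lt_l^2=d\|\phi\|^4.
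\end{equation}

By Eichler \cite{Ei}, if $\nu\ge1$, $\psi\in\cB_\nu$ and $T_n\psi=\lambda_\psi(n)\psi$, then
$f_\psi(z)=\sum\lambda_\psi(n)n^{\nu+1/2}e^{2\pi inz}$ is a newform of weight $2\nu+2$ and
level $N$, and distinct $\psi$ give distinct newforms. All $L$-functions below are
finite Euler products with centre $1/2$. We use the bound
$L(1,\operatorname{ad}f_\psi)\gg\nu^{-\eps}$ of \cite{HL}.

\begin{proposition}\label{ichino}
For $\psi\in\cB_\nu$ and $1\le l\le2\nu$,
$$t_l(\psi)^2\ll\nu^{\eps-1}\sum_{\varphi\in\cB_l}
\bigl|L(\tfrac12,f_\psi\times f_\psi\times f_\varphi)\bigr|.$$
\end{proposition}

\noindent{\it Proof.}
Let $T$ be an invariant trilinear form of norm one on $H_\nu\otimes H_\nu\otimes H_l$.
Since $\psi$ is real and $R^\times$-invariant, Schur's lemma gives
$$\|\Pi_l\|^2=(2l+1)\sum_{\varphi\in\cB_l}|T(\psi,\psi,\varphi)|^2.$$
Write $(\psi_1,\psi_2,\psi_3)=(\psi,\psi,\varphi)$ and $(d_1,d_2,d_3)=(d,d,2l+1)$, and choose
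unit vectors $v_i$ with $T(v_1,v_2,v_3)\ne0$. The functions
$F_i(g)=\sqrt{d_i}\langle gv_i,\psi_i\rangle$ are automorphic forms of norm one on
$D^\times$, and
$$\Bigl|\int_GF_1F_2F_3\Bigr|^2=d_1d_2d_3\,|T(v_1,v_2,v_3)|^2\,|T(\psi,\psi,\varphi)|^2.$$
The triple product formula \cite[Theorem 1.1]{Ic} (see also \cite{BS}) states that the
left side equals
$$c\,\frac{L(\frac12,f_\psi\times f_\psi\times f_\varphi)}
{L(1,\operatorname{ad}f_\psi)^2L(1,\operatorname{ad}f_\varphi)}
\int_G\prod_i\langle gv_i,v_i\rangle\,dg .$$
Here $c\ll1$ comes from the measures and the place $N$. The last integral is
$|T(v_1,v_2,v_3)|^2$, and the assertion follows. \qed

\medskip
We call a sequence of real unit vectors $\psi\in H_\nu$, $\nu\to\infty$,
{\it admissible} if for every $\eps>0$
\begin{equation}\label{adm}
\sum_{1\le l\le L}t_l(\psi)^2\ll\nu^{\eps-1}L^2\qquad(L\ge\nu^{1/4}).
\end{equation}
For $L\ge\nu$ this is automatic by (\ref{tl}). By Proposition \ref{ichino}, the whole
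Hecke basis is admissible under the following consequence of the Lindel\"of
hypothesis.

\medskip\noindent
{\bf Mean Lindel\"of hypothesis.} {\it For $\psi\in\cB_\nu$ and $\nu^{1/4}\le L\le\nu$,}
$$\sum_{1\le l\le L}\ \sum_{\varphi\in\cB_l}
\bigl|L(\tfrac12,f_\psi\times f_\psi\times f_\varphi)\bigr|\ll\nu^\eps L^2.$$

\medskip
We shall prove (i) and (ii) for every admissible sequence, and show at the end that
there is an admissible set of density one.

For $h\ge0$ and a real weight $w$ consider
$$Q_{h,w}=\sum_mw(m)u_m\overline{u_{m+h}}=\langle Au,u\rangle,\qquad Ae_m=w(m)e_{m+h}.$$
For each $h\le l\le2\nu$ the operators of this shape meet the component $H_l$ in a
line. Let $C_l(m)$ be a real weight of norm one that spans it (a row of
Clebsch--Gordan coefficients), and put $\hat w(l)=\sum_m w(m)C_l(m)$. Then
$Q_{h,w}=\sum_lQ^l$ with $Q^l(g)=d\tr(A_l\,g^{-1}\Pi_l\,g)$. We have
$Q^0=\delta_{h0}\|\phi\|^2\sum w$ and $Q^l(gk_\theta)=e^{ih\theta}Q^l(g)$. By Schur's
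relations the $Q^l$ are orthogonal, and
\begin{equation}\label{schur}
\|Q^l\|_2^2=\frac{d\,\hat w(l)^2\,t_l^2}{2l+1},\qquad
\|Q^l\|_\infty\le\sqrt d\,|\hat w(l)|\,t_l .
\end{equation}

Let $\Delta w(m)=w(m+1)-w(m)$. For $1\le M\le\nu$ we say that $w$ is {\it $M$-regular} if
it is supported in a subinterval of $[-\nu/8,\nu/8]$ of length $O(M)$ and
$\Delta^jw\ll_jM^{-j}$ for all $j\ge0$. We fix a smooth function $W$ with
$1_{[-1,1]}\le W\le1_{[-2,2]}$. The next lemma is proved in the Appendix.

\begin{lemma}\label{cg}
Let $0\le h\le\sqrt\nu$ and $\max(1,h)\le l\le2\nu$. Put $\kappa=1$ if $l\ge2h$, and
$\kappa=h$ otherwise.
\begin{itemize}
\item[(a)] If $l\le\nu$ and $|m|\le\nu/4$, then $C_l(m)^2\ll\kappa/\nu$ and
$(\Delta C_l(m))^2\ll\kappa l^2/\nu^3$.
\item[(b)] If $|m|\le\sqrt\nu$, then $(C_l(m+2)-C_l(m))^2\ll l/\nu^2$.
\item[(c)] Let $w$ be $M$-regular and $hM\le\nu$. Then for every $j$ we have
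$\hat w(l)\ll_jM\sqrt{\kappa/\nu}\,(1+lM/\nu)^{-j}$ if $l\le\nu$, and
$\hat w(l)\ll_jM^{-j}$ if $l>\nu$.
\end{itemize}
\end{lemma}

We first deduce two estimates valid for all spherical harmonics.

\begin{lemma}\label{apriori}
For $\phi\in H_\nu$ and $|m|,|n|\le\sqrt\nu/2$,
\begin{gather}
\int_G|u_m|^6\ll\nu^{1+\eps}\|\phi\|^6,\label{ST}\\
\int_G|u_{m+2}\overline{u_{n+2}}-u_m\overline{u_n}|^2\ll\|\phi\|^4.\label{null}
\end{gather}
For $m=0$ one may take $\eps=0$ in {\rm(\ref{ST})}.
\end{lemma}

\noindent{\it Proof.}
The last statement is Sogge's theorem \cite{So1}. The bound (\ref{null}) follows from
(\ref{schur}), Lemma \ref{cg}(b) and (\ref{tl}).

For (\ref{ST}) let $\|\phi\|=1$ and let $M$ run over the powers of two in
$[\nu^\eps,\nu/100]$. Let $w_M$ be the multiple of $W((\cdot-m)/M)$ with sum one, and
put $F_M=Q_{0,w_M}$. Then $|u_m|^2\ll MF_M$ and $0\le F_M\ll\nu/M$. The weight
$w=w_M-w_{2M}$ has sum zero. So for $l\le\nu$ Lemma \ref{cg}(a) gives
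$$\hat w(l)^2\ll\nu^{-1}\min(1,lM/\nu)^2\le lM/\nu^2,$$
and by Lemma \ref{cg}(c) the final bound also holds for $l>\nu$. Now (\ref{schur}) and
(\ref{tl}) give $\|F_M-F_{2M}\|_2^2\ll M$, whence $\|F_M-F_{2M}\|_3^3\ll\nu$. Since
$F_M\ll1$ for the largest $M$, we obtain (\ref{ST}) by telescoping. \qed

\medskip
From here up to Proposition \ref{uniform}, $\psi$ runs through an admissible sequence
and $u=u^\psi$. We put $X=\nu^{1/50}$.

\begin{lemma}\label{variance}
Let $0\le h\ll X$, let $\nu^\eps\le M\le\nu^{0.8}$, and let $w$ be $M$-regular. Then
$Q_{h,w}=\delta_{h0}\sum w+Q'+Q''$, where
$$\|Q'\|_\infty\ll M\nu^{-1/10},\qquad\|Q''\|_2^2\ll\nu^\eps M,\qquad
\|Q''\|_\infty\ll\nu^{1+\eps}M^{-1/2}.$$
Moreover $Q''(gk_\theta)=e^{ih\theta}Q''(g)$.
\end{lemma}

\noindent{\it Proof.}
Let $Q'$ be the sum of the $Q^l$ with $1\le l\le\nu^{1/4}$, and $Q''$ the sum over
larger $l$. By (\ref{adm}) we have $\sum_{1\le l\le L}t_l\ll\nu^{\eps-1/2}L^{3/2}$ for
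$L\ge\nu^{1/4}$. So (\ref{schur}) and Lemma \ref{cg}(c) give
$Q'\ll MX^{1/2}\nu^{\eps-1/8}$. In $Q''$ we have $\kappa=1$, and the terms with $l>\nu$
are negligible. Summing over dyadic $L$, we get
\begin{align*}
\|Q''\|_2^2&\ll M^2\sum_L(1+LM/\nu)^{-4}\nu^{\eps-1}L\ll\nu^\eps M,\\
\|Q''\|_\infty&\ll M\sum_L(1+LM/\nu)^{-2}\nu^{\eps-1/2}L^{3/2}\ll\nu^{1+\eps}M^{-1/2}.
\end{align*}
\qed

\medskip
Next we sort the points of $G$ by the largest scale at which they carry too much
mass. Fix integers $a$ and $K\ge1$ with $|a|,K\ll X$, and define $v=Su$ by
$$v_m=K^{-1/2}\sum_{0\le j<K}u_{m+2j},$$
where $u_m=0$ for $m>\nu$. For $K=1$ this is $u$. In general it selects the waves
travelling within an angle of about $1/K$ of one line. Let $P_n$ be the projection onto
the span of the $e_m$ with $|m-a|\le n$, and put $E_n(g)=\|P_nv(g)\|^2$. By a
{\it scale} we mean a power of two in $[1,\nu^{0.8}]$. For a scale $M$ let
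$$\Omega_M^*=\{g:\ E_n(g)>10n\text{ for some scale }n\ge M\}.$$
We claim that
\begin{equation}\label{rare}
\vol\Omega^*_M\ll\nu^\eps K/M,\qquad\text{and}\qquad
\Omega_M^*=\emptyset\ \text{ if }M\ge\nu^{0.7}.
\end{equation}
We may assume $M\ge\nu^\eps$. Majorize $E_n$ by $\sum_mW((m-a)/n)|v_m|^2$. This is the
sum over $0\le j<K$ of forms $Q_{2j,w_j}$, together with their conjugates for $j>0$.
Each $w_j$ is $K^{-1}$ times a sum of at most $K$ weights that are $n$-regular. Apply
Lemma \ref{variance}. The constant term is at most $5n$, and the terms $Q'$ add up to
$o(n)$. The terms $Q''$ transform by distinct characters of $k_\theta$, so their sum has
mean square $O(\nu^\eps Kn)$. For $n\ge\nu^{0.7}$ this sum is $o(n)$ everywhere. Now
(\ref{rare}) follows from Chebyshev's inequality.

For $z\in\mathbf C$ let $\tau(z)=\exp((zJ_+-\bar zJ_-)/2\nu)\in G$. This rotation moves
$x_0$ through the distance $|z|/\nu$. If $F\ge0$ is right invariant under the $k_\theta$,
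then for $M\le\nu$
\begin{equation}\label{slice}
\int_{|z|\le M}F(\tau(z))\,dz\ll\nu^2\int_GF,
\end{equation}
where $dz$ is area measure.

\begin{lemma}\label{stop}
There is an absolute constant $\Lambda\ge10$ with the following property. Let
$\Omega_M$ be the set of $g$ for which $M$ is the largest scale with $E_M(g)>\Lambda M$.
Suppose that $g\tau(z_0)\in\Omega_M$ for some $|z_0|\le M$. Then $g\in\Omega_M^*$, and there
is $\phi\in H_\nu$ with $\|\phi\|^2\ll M/\nu$ such that
$$\bigl\|P_{2M}\bigl(v(g\tau(z))-u^\phi(\tau(z))\bigr)\bigr\|\ll1\qquad(|z|\le M).$$
If $K=1$, the right side may be replaced by $2^{-M}$.
\end{lemma}

\noindent{\it Proof.}
Since $\Omega_M\subset\Omega_M^*$, we have $M<\nu^{0.7}$. In this proof operators carry the
operator norm. Let $\tau=\tau(z)\tau(z')$ with $|z|,|z'|\le M$. The exponent of $\tau(z)$
is tridiagonal and has norm $|z|$. So the part of degree $j$ in the expansion of
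$\tau^{-1}$ moves indices by at most $j$ and has norm at most $(2M)^j/j!$. Hence
\begin{equation}\label{speed}
\|P_n\tau^{-1}(1-P_{n'})\|\ll2^{n-n'}\qquad(n'\ge n+12M).
\end{equation}
For $|m|\ll\nu^{0.7}$ and $0\le j\le2K$ we have $c_{m+j}-c_m\ll K\nu^{-0.3}$. On this range
of indices the commutator of $S$ with the exponent of $\tau(z)$ therefore has norm
$O(K^{3/2}\nu^{-0.6})$. By Duhamel's formula and (\ref{speed}), the same bound holds for
$P_{2M}[S,\tau^{-1}]$. As $u(g_1\tau)=\tau^{-1}u(g_1)$ has norm $\sqrt d$, we obtain
\begin{equation}\label{transport}
\|P_{2M}(v(g_1\tau)-\tau^{-1}v(g_1))\|\ll K^{3/2}\nu^{-0.1}=o(1)\qquad(g_1\in G).
\end{equation}
The left side is zero if $K=1$.

Suppose now that $E_n(g_1)\le\lambda n$ for all scales $n>M$, where $\lambda\ge1$. Put
$\xi=P_{16M}v(g_1)$, so that $\|\xi\|^2\le16\lambda M$. For $|m-a|>M$ we have
$|v_m(g_1)|\ll\sqrt\lambda\,|m-a|$; beyond the largest scale this follows from
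$\|v\|^2\le Kd$. So (\ref{speed}) gives
$$\|P_{2M}\tau^{-1}(v(g_1)-\xi)\|\ll\sqrt\lambda\,2^{-M}.$$
Together with (\ref{transport}) this yields
\begin{equation}\label{local}
\|P_{2M}(v(g_1\tau)-\tau^{-1}\xi)\|\ll\sqrt\lambda,
\end{equation}
with an extra factor $2^{-M}$ if $K=1$. In particular $E_M(g_1\tau)\le C\lambda M$ with an
absolute constant $C\ge1$.

Take $\Lambda=10C$. If $g\notin\Omega_M^*$, the choice $g_1=g$, $\lambda=10$ contradicts
$g\tau(z_0)\in\Omega_M$. For the remaining assertion apply (\ref{local}) with
$g_1=g\tau(z_0)$, $\lambda=\Lambda$ and $\tau=\tau(-z_0)\tau(z)$, and take
$\phi=\tau(z_0)\xi/\sqrt d$. \qed

\medskip
By right invariance of the Haar measure, the first assertion of the lemma shows that
for every $F\ge0$
\begin{equation}\label{discs}
\int_{\Omega_M}F\le\vol(\Omega_M^*)\,\sup_g\frac1{\pi M^2}\int_{|z|\le M}F(g\tau(z))\,dz.
\end{equation}
Here the supremum is over those $g$ whose disc meets $\Omega_M$.

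\begin{proposition}\label{six}
For $|a|,K\ll X$ we have $\int_G|v_a|^6\ll\nu^\eps K$. In particular
$\int_G|u_a|^6\ll\nu^\eps$.
\end{proposition}

\noindent{\it Proof.}
Outside the sets $\Omega_M$ we have $|v_a|^2\le E_1\le\Lambda$. On a disc that meets
$\Omega_M$, Lemma \ref{stop}, (\ref{slice}) and (\ref{ST}) give
$$\int_{|z|\le M}|v_a(g\tau(z))|^6\,dz\ll M^2+\nu^{3+\eps}(M/\nu)^3\ll\nu^\eps M^3.$$
So by (\ref{discs}) and (\ref{rare})
\begin{equation}\label{onescale}
\int_{\Omega_M}|v_a|^6\ll\nu^\eps M\vol\Omega_M^*\ll\nu^\eps K.
\end{equation}
There are $O(\log\nu)$ scales. \qed

\medskip
For an asymptotic formula we need more: the large values of an average of the
$|u_m|^2$ must contribute little to its third moment.

\begin{proposition}\label{tail}
Let $|a|\ll X$, let $H\le X$ be a scale, and put $\cE=\sum_{|m-a|\le H}|u_m|^2$. Then
$$\int_{\cE>\Lambda H}(\cE/H)^3\ll\nu^\eps H^{-1/3}.$$
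\end{proposition}

\noindent{\it Proof.}
By Proposition \ref{six} we may assume that $H$ is large. Let $K=\lfloor H^{1/3}\rfloor$.
Consider the vectors $x=(u_m)$ and $y=(u_{m+2})$, indexed by $|m-a|\le2H-2$, and put
$$\cN=\sum_{m,n}|y_m\overline{y_n}-x_m\overline{x_n}|^2
=\|x\|^4+\|y\|^4-2|\langle x,y\rangle|^2.$$
We call a point with $\cE>\Lambda H$ broad if $\cN\ge\cE^2/(32K^2)$, and narrow
otherwise.

For the broad points we use the sets $\Omega_M$ formed with $v=u$. A broad point lies
in $\Omega_M$ for some $M\ge H$, and there $\cE\le E_{2M}\le2\Lambda M$. Thus
$(\cE/H)^3\ll K^2MH^{-3}\cN$. On a disc that meets $\Omega_M$ we have
$\cN(g\tau(z))\ll\cN^\phi(\tau(z))+1$, where $\cN^\phi$ is formed with the $\phi$ of Lemma
\ref{stop}. By (\ref{slice}) and (\ref{null}), the mean of $\cN$ over the disc is
$O(H^2)$. So by (\ref{discs}) and (\ref{rare}) the broad points contribute
$$\ll\sum_M\nu^\eps M^{-1}\cdot K^2MH^{-1}\ll\nu^\eps H^{-1/3}.$$

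At a narrow point $g$ choose $\alpha$ with $\langle y,e^{i\alpha}x\rangle\ge0$. Then
$\|y+e^{i\alpha}x\|^2\ge\cE$, and
$$\|y-e^{i\alpha}x\|^2\,\|y+e^{i\alpha}x\|^2
=(\|x\|^2+\|y\|^2)^2-4|\langle x,y\rangle|^2\le2\cN.$$
So $\|y-e^{i\alpha}x\|\le\sqrt\cE/(4K)$. Let $0\le j<K$ and $|2\theta-\alpha|\le1/(4K)$. By
telescoping, the vector $(e^{-2ij\theta}u_{m+2j})_{|m-a|\le H}$ is within $\sqrt\cE/2$ of
$(u_m)_{|m-a|\le H}$. Now form $v$ with the present $K$. Summing over $j$, we get
$$\sum_{|m-a|\le H}|v_m(gk_\theta)|^2\ge K\cE/4$$
for $\theta$ in an interval of length $1/(4K)$. By H\"older's inequality,
$$K^2(\cE/H)^3\ll\frac1H\sum_{|m-a|\le H}\int_0^{2\pi}|v_m(gk_\theta)|^6\,d\theta.$$
By Proposition \ref{six} the narrow points therefore contribute $O(\nu^\eps/K)$. \qed

\medskip
We can now evaluate the moments
$$\cM_r(m_1,\dots,m_r;n_1,\dots,n_r)=\int_G\prod_{i=1}^ru_{m_i}\overline{u_{n_i}}.$$

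\begin{proposition}\label{wick}
Let all indices be $O(X)$. Then
\begin{multline}\label{wick4}
\cM_2=\delta_{m_1n_1}\delta_{m_2n_2}+\delta_{m_1n_2}\delta_{m_2n_1}\\
+(-1)^{m_1+n_1}\delta_{m_1,-m_2}\delta_{n_1,-n_2}+O(\nu^{\eps-1/100}).
\end{multline}
For integers $1\le M\le X$,
\begin{equation}\label{wick6}
\frac1M\sum_{t=1}^M\int_G\prod_{i=1}^3u_{m_i+t}\overline{u_{n_i+t}}
=\sum_{\pi\in S_3}\prod_{i=1}^3\delta_{m_in_{\pi(i)}}+O(\nu^\eps M^{-1/28}).
\end{equation}
\end{proposition}

\noindent{\it Proof.}
By Proposition \ref{six}, $\cM_r\ll\nu^\eps$ for $r\le3$. On functions of the indices let
$x_i$ be the shift $m_i\mapsto m_i+1$, and let $y_i$ be the shift $n_i\mapsto n_i-1$. As
an operator on $H_\nu^{\otimes r}$, the matrix $\cM_r$ commutes with $G$, and hence with
$J_\pm$. In our range $c_m=\sqrt{\nu(\nu+1)}\,(1+O(X^2\nu^{-2}))$. It follows that
\begin{equation}\label{ward}
U\cM_r,\ V\cM_r\ll\nu^{\eps-2}X^2,
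\end{equation}
where $U=\sum(x_i-y_i)$ and $V=\sum(x_i^{-1}-y_i^{-1})$.

Let $H\le X$ be a scale, and let $w$ be the multiple of $W(2\,\cdot/H)$ with sum one. Put
$$\sigma_{m,n}=\sum_tw(t)u_{m+t}\overline{u_{n+t}}-\delta_{mn}.$$
Then
\begin{equation}\label{sigma}
\|\sigma_{m,n}\|_2\ll\nu^\eps H^{-1/2},\qquad\|\sigma_{m,n}\|_3\ll\nu^\eps H^{-1/9}.
\end{equation}
The first bound follows from Lemma \ref{variance}, or from Proposition \ref{six} if
$H\le\nu^\eps$. For the second, let $\cE'$ be the larger of the sums $\cE$ centred at $m$
and at $n$, so that $\sigma_{m,n}\ll1+\cE'/H$. Where $\cE'\le\Lambda H$ we have
$|\sigma_{m,n}|^3\ll|\sigma_{m,n}|^2$. Elsewhere Proposition \ref{tail} applies.

Given three monomials $z_1,z_2,z_3$ in the shifts, with coefficients $\pm1$, put
$\cA_j=\sum_tw(t)z_j^t$. Then $1-\cA_j$ is $1-z_j$ times a Laurent polynomial whose
coefficients have absolute sum $O(H)$. Moreover
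$$1=\prod_j(1-\cA_j)+\cA_1+(1-\cA_1)\cA_2+(1-\cA_1)(1-\cA_2)\cA_3.$$
So every function $\cK$ of the indices satisfies
\begin{equation}\label{incl}
\cK\ll H^3\sup\Bigl|\prod_j(1-z_j)\,\cK\Bigr|+\max_j\,\sup|\cA_j\cK|,
\end{equation}
with suprema over indices within $O(H)$ of the given ones.

For $r=2$ take $z_1=x_1/y_1$, $z_2=x_1/y_2$, $z_3=-x_1/x_2$. Let $\cW$ be the main term of
(\ref{wick4}) and put $\cK=\cM_2-\cW$. The $j$-th term of $\cW$ is fixed by $z_j$, so
$\prod(1-z_j)\cW=0$. The identity
$$(x_1+x_2)(x_1-y_1)(x_1-y_2)=x_1^2\,U+x_1x_2y_1y_2\,V$$
and (\ref{ward}) now give $\prod(1-z_j)\cK\ll\nu^{\eps-2}X^2$.

The operator $\cA_j$ makes the other two terms of $\cW$ of size $O(1/H)$, because at
most one $t$ contributes. In the integral $\cM_2$, for $j=1,2$, it replaces
$u_{m_1}\overline{u_{n_j}}$ by $\delta_{m_1n_j}+\sigma_{m_1,n_j}$. Since $\psi$ is real, $\cA_3$
replaces $u_{m_1}u_{m_2}$ by $(-1)^{m_2}(\delta_{m_1,-m_2}+\sigma_{m_1,-m_2})$. In each case the
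Kronecker symbol yields the $j$-th term of $\cW$. So $\cA_j\cK\ll\nu^\eps H^{-1/2}$ by
(\ref{sigma}). Taking $H\asymp X$ in (\ref{incl}) proves (\ref{wick4}).

For $r=3$ take $z_j=x_1/y_j$. The shift $s=x_1x_2x_3/(y_1y_2y_3)$ raises all six indices
by one, so the left side of (\ref{wick6}) is $\cM^*=M^{-1}\sum_{t=1}^Ms^t\cM_3$. Thus
$U\cM^*$, $V\cM^*$ and $(s-1)\cM^*$ are all $O(\nu^\eps/M)$. The elementary symmetric
polynomials $p_1,p_2,p_3$ satisfy
\begin{gather*}
p_1(x)-p_1(y)=U,\qquad p_3(x)-p_3(y)=p_3(y)(s-1),\\
p_2(x)-p_2(y)=p_3(y)\Bigl((s-1)\sum x_i^{-1}+V\Bigr).
\end{gather*}
Since $\prod_j(x_1-x_j)=0$, we have
$$\prod_j(x_1-y_j)=\sum_{i=1}^3(-1)^ix_1^{3-i}\bigl(p_i(y)-p_i(x)\bigr).$$
Hence $\prod(1-z_j)\cM^*\ll\nu^\eps/M$.

Now let $\cW$ be the main term of (\ref{wick6}), let $\cW_j$ be its part with $\pi(1)=j$,
and put $\cK=\cM^*-\cW$. As before, $\prod(1-z_j)\cW=0$ and $\cA_j\cW=\cW_j+O(1/H)$. On the
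other hand, $\cA_j\cM^*$ is $\delta_{m_1n_j}$ times the average over $t$ of a fourth moment,
plus an average of integrals of one $\sigma$ against four functions $u$ or $\bar u$. By
(\ref{wick4}) the first part is $\cW_j+O(M^{-1}+\nu^{\eps-1/100})$. By H\"older's
inequality, (\ref{sigma}) and Proposition \ref{six}, the second is
$O(\nu^\eps H^{-1/9})$. For $H\le M$, (\ref{incl}) therefore gives
$$\cK\ll\nu^\eps(H^3/M+H^{-1/9}).$$
We take $H\asymp M^{9/28}$. \qed

\medskip
Part (ii) of the Theorem is (\ref{wick6}) with all $m_i$ and $n_i$ zero. The formula
(\ref{wick4}) lets us remove the factor $\nu^\eps$ below the sixth moment, which
completes part (i).

\begin{proposition}\label{uniform}
For $0<p<6$ we have $\int_{S^2}|\psi|^p\ll_p1$.
\end{proposition}

\noindent{\it Proof.}
Take $a=0$ and $K=1$. For $n\le\nu^{1/200}$ the function $E_n$ has mean $2n+1$ and, by
(\ref{wick4}), variance $O(n)$. Hence $\vol\{E_n>10n\}\ll1/n$ for these $n$. Using
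(\ref{rare}) for the larger scales, we get $\vol\Omega_M^*\ll M^{\eps-1}$ for every scale
$M$. Since (\ref{ST}) holds with $\eps=0$ for $m=0$, the first inequality in
(\ref{onescale}) holds without the factor $\nu^\eps$. So
$\int_{\Omega_M}u_0^6\ll M^\eps$, and by H\"older's inequality
$$\int_{\Omega_M}|u_0|^p\ll M^{\eps-(1-p/6)}.$$
For $\eps<1-p/6$ this is summable over the scales. Outside the $\Omega_M$ the function
$u_0$ is bounded. \qed

\medskip
It remains to prove the unconditional part of the Theorem. This is an upper bound
for a quantum variance in the sense of Luo and Sarnak \cite{LS}. We obtain it from the
Petersson norm of a theta series, as is done in \cite{Ne,KS}.

\begin{proposition}\label{density}
For $L\ge Y^{1/4}$,
\begin{equation}\label{qv}
\sum_{Y\le\nu\le2Y}\ \sum_{\psi\in\cB_\nu}\ \sum_{1\le l\le L}t_l(\psi)^2\ll Y^{1+\eps}L^2.
\end{equation}
Consequently $\bigcup\cB_\nu$ has an admissible subset of density one.
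\end{proposition}

\noindent{\it Proof.}
We first show that for $Y\le\nu\le2Y$ and arbitrary complex numbers $a_\psi$,
\begin{equation}\label{lower}
\sum_{\psi\in\cB_\nu}|a_\psi|^2\ll Y^{\eps-1}\sum_{n\le CY}|b(n)|^2,\qquad
b(n)=\sum_\psi a_\psi\lambda_\psi(n),
\end{equation}
where $C$ is a large constant. Let $k=2\nu+2$ and $F=\sum a_\psi f_\psi$. The Petersson
norm of $f_\psi$ has square $\asymp(4\pi)^{-k}\Gamma(k)L(1,\operatorname{ad}f_\psi)$, so
$$\langle F,F\rangle\gg Y^{-\eps}(4\pi)^{-k}\Gamma(k)\sum|a_\psi|^2.$$
As $N$ is prime, the curve $Y_0(N)$ is covered by the strip $0\le x\le1$,
$y\ge\sqrt3/(2N)$, together with its image under the Fricke involution. The
involution acts on $f_\psi$ by $-\sqrt N\lambda_\psi(N)$, and so replaces $b(n)$ by
$-\sqrt N\,b(Nn)$. Parseval's identity gives
$$\langle F,F\rangle\ll(4\pi)^{-k}\sum_n\bigl(|b(n)|^2+|b(Nn)|^2\bigr)
\int_{cn}^\infty y^{k-2}e^{-y}\,dy,$$
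with $c=2\pi\sqrt3/N$. The integral is at most $\Gamma(k-1)\min(1,2^ke^{-cn/2})$. Since
$|b(n)|^2\ll Yn^2\sum|a_\psi|^2$, the terms with $n>CY/N$ can be absorbed on the left.
This proves (\ref{lower}).

On $H_\nu$ we have $T_n=\sum_\psi\lambda_\psi(n)\Pi_\psi$. Apply (\ref{lower}) to the
coordinates of $(\Pi_\psi)_l$. The left side of (\ref{qv}) is then
\begin{equation}\label{hecke}
\ll Y^{\eps-1}\sum_{n\le CY}\ \sum_{\nu\le2Y}\ \sum_{1\le l\le L}(2\nu+1)\|(T_n)_l\|^2.
\end{equation}
The scalars $\gamma$ in $T_n$ contribute only to $l=0$, so we discard them. Let
$$p_L=\sum_l(2l+1)e^{-l(l+1)/L^2}\chi_l$$
be the heat kernel of $G$, where $\chi_l$ is the character of $H_l$. It satisfies
$0\le p_L(g)\ll L^3\exp(-c'L^2|g|^2)$, with $|g|$ the angle of $g$ and $c'>0$. By
positivity we may insert the weights $e^{-l(l+1)/L^2}e^{-\nu(\nu+1)/Y^2}$ and sum over all
$l$ and $\nu$. This bounds (\ref{hecke}) by a constant times
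\begin{equation}\label{heat}
Y^{\eps-1}\sum_{n\le CY}\frac1n\sum_{\gamma,\gamma'}
\int_Gp_L(g)\,p_Y(g\gamma g^{-1}\gamma'^{-1})\,dg,
\end{equation}
where $\gamma,\gamma'$ run over the nonscalar elements of $R$ of norm $n$.

Up to a negligible error, and after changing the sign of $\gamma'$ if necessary, we may
restrict to
$$|g|\le Y^\eps/L,\qquad|g\gamma g^{-1}-\gamma'|\ll Y^{\eps-1}\sqrt n=o(1).$$
Then $\gamma$ and $\gamma'$ have the same trace $t\ll\sqrt Y$. Write $2\gamma=t+\beta$ and
$2\gamma'=t+\beta'$. The vectors $\beta,\beta'$ lie in a fixed lattice of rank three, and
$$0<|\beta|=|\beta'|\ll\sqrt Y,\qquad|\beta-\beta'|\ll Y^\eps|\beta|/L.$$
The rotation $g$ must send the direction of $\beta$ into a given cap of radius
$O(Y^{\eps-1}\sqrt n/|\beta|)$. So the relevant $g$ have measure
$\ll Y^{\eps-2}n|\beta|^{-2}L^{-1}$, and the integral is $\ll Y^{1+\eps}L^2n|\beta|^{-2}$.

We count the pairs with $|\beta|\asymp Z$. There are $O(Z^3)$ with $\beta=\beta'$. Otherwise
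$\beta-\beta'$ is one of $O(Y^\eps Z/(L|\eta|))$ multiples of a primitive vector $\eta$, and
$\beta+\beta'$ is one of the $O(Z^2/|\eta|)$ lattice vectors of length $O(Z)$ orthogonal to
$\eta$. Summing over $|\eta|\ll Y^\eps Z/L$ gives $O(Y^\eps Z^4/L^2)$ pairs. Therefore
$$\sum_{\beta,\beta'}|\beta|^{-2}\ll Y^\eps(Y^{1/2}+Y/L^2)\ll Y^{1/2+\eps}.$$
After summation over $t$, (\ref{heat}) is $O(Y^{1+\eps}L^2)$. This proves (\ref{qv}).

There are $\asymp Y^2$ eigenfunctions with $Y\le\nu\le2Y$. Fix $\delta>0$ and apply
(\ref{qv}) to the powers of two $L\ll Y$. It shows that all but $O(Y^{2-\delta+\eps})$ of
them satisfy $\sum_{1\le l\le L}t_l^2\le\nu^{\delta-1}L^2$ for every $L\ge\nu^{1/4}$. Letting
$\delta$ tend to zero slowly with $Y$ gives an admissible set of density one. \qed

\medskip\noindent
{\it Remark.} By Proposition \ref{uniform} the functions $\psi^5$ are uniformly
integrable along an admissible sequence. For such sequences the case $q=5$ of the
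Conjecture would therefore follow from convergence in distribution to any symmetric
law. Proposition \ref{six} and the inequality $\|\psi\|_\infty\le d^{1/3}\|\psi\|_6$, valid
up to a constant, also give $\|\psi\|_\infty\ll\nu^{1/3+\eps}$.

\medskip\noindent
{\it Remark.} The equations $U=V=0$ describe closed equilateral polygons in the plane.
The proof of Proposition \ref{wick} works when every solution is a pairing. This is
true for quadrilaterals, and for hexagons with $s=1$. It is false for pentagons and for
general hexagons, and this is why we cannot evaluate $\int\psi^5$ or $\int\psi^6$.

\section*{Appendix: Proof of Lemma \ref{cg}}

The Casimir operator of the conjugation action is
$$\cC A=2\nu(\nu+1)A-2J_3AJ_3-J_+AJ_--J_-AJ_+.$$
It acts on $H_l$ by $l(l+1)$. On the weights $w(m)$, $-\nu\le m\le\nu-h$, it becomes
$$\cC w(m)=b_{m-1}\Delta w(m-1)-b_m\Delta w(m)+q_mw(m),$$
where $b_m=c_mc_{m+h}$ and
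$$q_m=h^2+\tfrac12(c_m-c_{m+h})^2+\tfrac12(c_{m-1}-c_{m+h-1})^2.$$
Note that $b_{-\nu-1}=b_{\nu-h}=0$. On the interval $I=\{|m|\le\nu/3\}$ we have
$$b_m\ge\tfrac34\nu^2,\qquad q_m\le2h^2,\qquad\Delta^jb_m\ll_j\nu^{2-j},\qquad
\Delta^jq_m\ll_jh^2\nu^{-j}.$$

Write $C=C_l$, $\Delta_m=\Delta C(m)$ and $\mu_m=l(l+1)-q_m$. On $I$ we have $\mu_m\ll l^2$,
because $h\le l$. Summation by parts gives
$$\sum_m b_m\Delta_m^2+\sum_m q_mC(m)^2=l(l+1),$$
and so $\sum_I\Delta_m^2\ll l^2/\nu^2$. Consider the discrete Sonin function
\begin{align*}
s_m&=b_m\Delta_m^2+\mu_mC(m)C(m+1)\\
&=\Bigl(b_m-\frac{\mu_m}4\Bigr)\Delta_m^2+\frac{\mu_m}4\bigl(C(m)+C(m+1)\bigr)^2.
\end{align*}
The eigenvalue equation is $b_m\Delta_m-b_{m-1}\Delta_{m-1}=-\mu_mC(m)$. Multiplying it by
$\Delta_m+\Delta_{m-1}$, we find
$$s_m-s_{m-1}=(b_{m-1}-b_m)\Delta_m\Delta_{m-1}+(\mu_m-\mu_{m-1})C(m)C(m-1).$$
Thus the mean of $|s_m|$ on $I$ and the total variation of $s_m$ on $I$ are both
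$O(l^2/\nu)$. Hence $s_m\ll l^2/\nu$ on $I$.

(a) For $l\le\nu$ we have $b_m-\mu_m/4\gg\nu^2$. If $l\ge2h$, then also $\mu_m\ge l^2/2$, and
both bounds follow from the second expression for $s_m$. Now let $l<2h$. The mean of
$C^2$ on $I$ is $O(1/\nu)$ and its total variation is $O(l/\nu)$, so $C(m)^2\ll h/\nu$.
The bound for $s_m$ then gives $\nu^2\Delta_m^2\ll l^2h/\nu$.

(b) For $l\le\nu$ this follows from (a), since $\kappa l\ll\nu$. For $l>\nu$ and
$|m|\ll\sqrt\nu$ we have $\mu_m\gg\nu^2$ and $b_m-\mu_m/4\ge-O(\nu)$. As $\Delta_m^2\le2$ and
$s_m\ll\nu$, we get $C(m)+C(m+1)\ll\nu^{-1/2}$. Subtract this from the same bound at
$m+1$.

(c) Since $h\le\nu/M$, the weight $\cC^jw$ is $O_j((\nu/M)^{2j})$ and is supported on
$O_j(M)$ points with $|m|\le\nu/4$. We have
$$\hat w(l)=(l(l+1))^{-j}\sum_m\cC^jw(m)\,C(m)\qquad(j\ge0).$$
Now use (a) if $l\le\nu$, and $|C(m)|\le1$ if $l>\nu$. \qed

\end{document}
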